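\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fb}{\mathfrak b}
\newcommand{\fI}{\mathfrak i}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}\newcommand{\fr}{\mathfrak r}\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}\newcommand{\fk}{\mathfrak k}\newcommand{\fz}{\mathfrak z}
\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}\newcommand{\bB}{\mathbb B}
\newcommand{\bM}{\mathbb M}\newcommand{\bL}{\mathbb L}
\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
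\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\sT}{\mathsf T}\newcommand{\sY}{\mathsf Y}
\newcommand{\la}{\lambda}\newcommand{\al}{\alpha}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[Truncated current algebras]{A Borel--Weil--Bott theorem for truncated current algebras and Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to each dominant weight $\la$ a finite complex of finite-dimensional graded modules over $\fg\otimes\bC[t]/(t^k)$. These complexes are pairwise Ext-orthogonal and form a spanning class of the derived category. Their characters are explicit multiples of the Macdonald polynomials $P_\la(q,q^k)$. The construction uses an action of the double affine braid group. For $k=1$ this action extends the Bezrukavnikov--Riche action on equivariant coherent sheaves on the Springer resolution supported on the zero section.
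\end{abstract}

\maketitle

\section*{Introduction}

We fix a simply connected simple complex group $G$ with Lie algebra $\fg$, and a Borel subgroup $B$ with Lie algebra $\fb$. No assumption is made on the type of $\fg$.

Three classical facts describe the irreducible $\fg$-modules $V_\la$. They arise from characters of $B$ by Borel--Weil--Bott induction. There are no homomorphisms or extensions between different ones. Their characters are given by the Weyl formula.

The first fact has several analogues for the current algebra $\fg[t]$. In particular, Dumanski, Feigin and Finkelberg \cite{DFF} realize the global Demazure modules on Beilinson--Drinfeld Schubert varieties. The group scheme acting on these varieties has a finite-dimensional quotient with fibers $G(\bC[t]/\prod_{j=1}^k(t-c_j))$. For distinct points $c_j$ the fiber is $G^k$, and all three facts apply to it. When the points collide at the origin, its Lie algebra becomes the truncated current algebra
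\[
\fg_k=\fg\otimes\bC[t]/(t^k),
\]
which acts on the fusion products \cite{FL} of $k$ irreducible modules. The simple graded $\fg_k$-modules are again the $V_\la$, but now there are many extensions between them. The Euler form of $\fg_k$ is Macdonald's scalar product with parameters $(q,q^k)$; this observation goes back to Hanlon \cite{H}, see also \cite{FGT,Kh}. We show that all three facts survive the collision, once modules are replaced by finite complexes and Weyl characters by Macdonald polynomials.

Let $\fI=\fb+t\fg[t]$ be the Iwahori subalgebra and let $\fI_k=\fI/t^k\fI$. We write $\cD(\fa)$ for the bounded derived category of finite-dimensional graded weight modules over $\fa$. The symbol $\Ext^\bullet$ denotes the sum of the Hom spaces over all homological and grading shifts.

\begin{thma}
Let $k\ge1$.

\textup{(a)} The double affine braid group acts on $\cD(\fI_k)$, the relations holding up to isomorphism of functors. On the Grothendieck group one gets, up to the signs of the generators $T_i$, the polynomial representation of the double affine Hecke algebra with parameters $(q,q^k)$.

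\textup{(b)} The category $\cD(\fI_1)$ is equivalent to the full subcategory of $D^b\mathrm{Coh}^{G\times\mathbb G_m}(T^*(G/B))$ formed by the complexes supported on the zero section. The action in \textup{(a)} extends the affine braid group action of Bezrukavnikov and Riche on this category, conjugated by a line bundle.
\end{thma}

We use this action to pass from $\fg_k$ to $\fg_{k+1}$. Given a complex of $\fg_k$-modules, we
\begin{itemize}
\item restrict it along $\fI_k\to\fg_k$;
\item apply the braid lifting the translation by $\rho^\vee$;
\item view the result over $\fI/t^{k+1}\fg[t]$, twist it by $-\rho$, and apply Borel--Weil--Bott induction to $\fg_{k+1}$.
\end{itemize}
For a weight $\mu$, let $\bB_1(\mu)\in\cD(\fg)$ be the classical Borel--Weil--Bott induction of $\mu-\rho$. Performing the three steps $k-1$ times gives $\bB_k(\mu)\in\cD(\fg_k)$. For dominant $\la$ put $\bM_k(\la)=\bB_k(\la+k\rho)$, so that $\bM_1(\la)=V_\la$.

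\begin{thmb}
\textup{(a)} One has $\bB_k(\mu)=0$ if and only if $|\langle\mu,\al^\vee\rangle|<k$ for some root $\al$. Otherwise $w\mu=\la+k\rho$ for a unique $w\in W$ and a unique dominant $\la$, and $\bB_k(\mu)\simeq\bM_k(\la)[\ell(w)]$.

\textup{(b)} The cohomology of $\bM_k(\la)$ contains only modules $V_\eta$ with $\eta\le\la$, while $\Ext^\bullet(\bM_k(\la),V_\eta)=0$ unless $\eta\ge\la$.

\textup{(c)} One has $\Ext^\bullet(\bM_k(\la),\bM_k(\eta))=0$ for $\la\ne\eta$. If $N\in\cD(\fg_k)$ satisfies $\Ext^\bullet(\bM_k(\la),N)=0$ for all $\la$, then $N=0$.

\textup{(d)} Up to a sign and a power of $q$, the character of $\bM_k(\la)$ equals
\[
\prod_{\al>0}\ \prod_{j=1}^{k-1}\bigl(1-q^{\langle\la+k\rho,\al^\vee\rangle-j}\bigr)\cdot P_\la(q,q^k).
\]
\end{thmb}

The closest earlier work is that of Kato, Khoroshkin and Makedonskyi \cite{KKM}; see also \cite{S}. They categorify the double affine Hecke algebra, with two independent parameters, using modules over the superalgebra $\fI[\xi]$. They also construct complexes whose characters are the monic Macdonald polynomials. Since these polynomials have denominators, those complexes cannot be finite in general. Our functors $T_i$ are modeled on theirs and on those of \cite{KT}. With the differential $\xi\mapsto t^k$ their superalgebra resolves $\fI_k$, so Theorem A(a) is a counterpart of their result. We prove it differently: for every parahoric subalgebra, $\cD(\fI_k)$ is a noncommutative base change of a Springer resolution, and the relations follow from \cite{BR,R}. Base change of this kind is used in \cite{BM}. The symmetry of $\fI_1=\fb\ltimes\fg/\fb$ under automorphisms of the affine Dynkin diagram is studied in \cite{BV,BuR}.

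The passage from $k$ to $k+1$ lifts the shift operator of Opdam and Cherednik \cite{O,Che} to a functor, and this functor is what produces finite complexes. The product in Theorem B(d) is the normalization of Chalykh's generalized Weyl formula \cite{Cha}.

Two limitations should be stated. The objects $\bM_k(\la)$ are not modules in general (Example \ref{sl2}), so Theorem B implies no positivity of Macdonald polynomials. It also does not address the conjectures on fusion products discussed in \cite[Appendix A]{DFF}.

Section \ref{gen} fixes notation and states the results that we quote. Theorem A is proved in Section \ref{action}. Section \ref{primary} studies the shift functor, and Section \ref{BWB} computes characters and proves Theorem B. The Appendix lists the main objects.

\section{Generalities}\label{gen}

\subsection{Roots and weights}
Let $\fh\subset\fb$ be a Cartan subalgebra. We denote by $\Phi\supset\Phi_+$ the roots of $\fg$ and of $\fb$, by $\al_i$, $i\in I=\{1,\dots,r\}$, the simple roots, and by $\theta$ the highest root. Let $W$ be the Weyl group, $P$ and $P^\vee$ the weight and coweight lattices, and $\rho$, $\rho^\vee$ the half-sums of positive roots and coroots. The set $P_+$ of dominant weights is ordered by dominance: $\eta\le\la$ if $\la-\eta$ is a sum of positive roots. The dominant conjugate of $\mu$ is $\mu^+$, and $\chi_\la=\ch V_\la$.

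For a set $S$ of roots let $\langle S\rangle$ be its sum. If $S\subset\Phi_+$, then $\rho-\langle S\rangle$ is a weight of $V_\rho$. Hence $\mu+\rho-\langle S\rangle$ is a weight of $V_{\mu^+}\otimes V_\rho$, and
\begin{equation}\label{rho}
(\mu+\rho-\langle S\rangle)^+\le\mu^++\rho\qquad(\mu\in P,\ S\subset\Phi_+).
\end{equation}

Choose an even integer $d>0$ with $d\langle P,P^\vee\rangle\subset\bZ$. Put $\widehat P=P\oplus\frac1d\bZ\delta$ and $q=e^\delta$. The loop algebra $\fg[t,t^{-1}]$ is $\widehat P$-graded, with $t$ of weight $\delta$. Let $\widehat I=I\cup\{0\}$, $\al_0=\delta-\theta$ and $\al_0^\vee=-\theta^\vee$; all coweights vanish on $\delta$. The extended affine Weyl group $W\ltimes P^\vee$ acts on $\widehat P$, with translations $t_\beta(\mu)=\mu-\langle\mu,\beta\rangle\delta$. It is generated by the reflections $s_i$, $i\in\widehat I$, and the group $\Omega$ of elements of length zero.

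\subsection{Truncated parahoric algebras}
For $J\subsetneq\widehat I$ let $\fp_J=\fl_J\oplus\fr_J\supset\fI$ be the parahoric subalgebra. Here $\fl_J\supset\fh$ is reductive with simple roots $\al_j$, $j\in J$, and $\fr_J$ is the sum of the other positive affine root spaces. Thus $\fp_\emptyset=\fI$, $\fp_I=\fg[t]$, and
\[
t\fp_J\subset\fr_J\subset\fI\subset\fp_J.
\]
Let $L_J$ be the connected reductive group with weight lattice $\widehat P$ and simple roots and coroots $\al_j,\al_j^\vee$, $j\in J$. Let $B_J$ be its Borel subgroup and $\Phi_J^+$ its set of positive roots. For $k\ge1$ put
\[
\fp_{J,k}=\fp_J/t^k\fp_J,\qquad \fq_{J,k}=\fI/t^k\fp_J .
\]
Each of these algebras $\fa$ is a semidirect product $\fl\ltimes\fn$ with $\fn$ nilpotent, where $\fl=\fl_J$ in the first case and $\fl=\fh$ in the second.

All modules are $\widehat P$-graded, with $\fh$ acting through the grading, and are locally finite over $\fl$. We use dg enhancements when taking cones of natural transformations. The character of a complex is the alternating sum of the characters of its cohomology. The simple modules over $\fI_k$ and $\fq_{J,k}$ are the one-dimensional modules $\bC_\mu$, $\mu\in\widehat P$.

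The modules coinduced from $\fl$ in the graded sense are injective and are unions of finite-dimensional submodules. Therefore $\cD(\fa)$ is the full subcategory of complexes with finite-dimensional total cohomology in the derived category of all modules. The same holds if we require a graded subalgebra of $\fn$ to act locally nilpotently. Moreover,
\begin{equation}\label{ext}
\Ext^\bullet(M,N)=H^\bullet(\fn,M^*\otimes N)^{\fl}.
\end{equation}
For $\fa=\fp_{J,k}$ the $\fh$-weights of both $\fa$ and $\fl$ add up to zero, so $\fl$ acts trivially on $\det\fn$. Poincar\'e duality for $\fn$ gives
\begin{equation}\label{dual}
\Ext^\bullet(M,N)=0\iff\Ext^\bullet(N,M)=0\qquad(M,N\in\cD(\fp_{J,k})).
\end{equation}

We need two kinds of adjoint functors. First, inflation along a surjection with kernel $\fk\subset\fn$ has a left and a right adjoint, whose cohomology is $H_\bullet(\fk,M)$ and $H^\bullet(\fk,M)$ respectively. Second, finite-dimensional modules over $\fp_{J,k}$ and $\fq_{J,k}$ are modules over the same algebra $\fr_J/t^k\fp_J$, equivariant under $L_J$ and $B_J$ respectively. So restriction from $\fp_{J,k}$ to $\fq_{J,k}$ has the left adjoint
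\[
\bL_J(M)=R\Gamma(L_J/B_J,\ L_J\times^{B_J}M^*)^*.
\]
Bott's theorem computes $\bL_J(\bC_\mu)$. In particular, for $\mu\in P$,
\begin{equation}\label{bott}
\bL_I(\bC_{\mu-\rho})=\begin{cases}V_{\mu^+-\rho}[\ell(w)]&\text{if $\mu$ is regular and $w\mu=\mu^+$,}\\ 0&\text{if $\mu$ is singular.}\end{cases}
\end{equation}

Let $\Res_J\colon\cD(\fp_{J,k})\to\cD(\fI_k)$ be restriction along $\fI_k\twoheadrightarrow\fq_{J,k}\subset\fp_{J,k}$. The kernel $t^k\fp_J/t^k\fI$ is abelian, with weights $k\delta-\al$ for $\al\in\Phi_J^+$. Hence $\Res_J$ has a left adjoint $\Ind_J$, and $\Ind_J\bC_\mu$ is an iterated extension of the objects
\begin{equation}\label{ind}
\bL_J\bigl(\bC_{\mu-\langle S\rangle+k|S|\delta}\bigr)[\,|S|\,],\qquad S\subset\Phi_J^+.
\end{equation}
The right adjoint of $\Res_J$ is $M\mapsto(\Ind_JM^*)^*$. We write $i$ for $\{i\}$ in subscripts.

\subsection{Hecke algebras and Macdonald polynomials}\label{hecke}
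Our reference is \cite[Chapters 3--5]{M}. The extended affine braid group is generated by $\Omega$ and elements $T_i$, $i\in\widehat I$, subject to the braid relations and to $\pi T_i\pi^{-1}=T_{\pi(i)}$. For a reduced expression $x=\pi s_{i_1}\cdots s_{i_n}$ put $T_x=\pi T_{i_1}\cdots T_{i_n}$. The double affine braid group is obtained by adjoining the lattice $\{X^\mu:\mu\in\widehat P\}$, with the relations $\pi X^\mu\pi^{-1}=X^{\pi\mu}$ and
\begin{equation}\label{cross}
T_iX^\mu=X^\mu T_i\ \text{ if }\langle\mu,\al_i^\vee\rangle=0,\qquad
T_iX^\mu T_i=X^{s_i\mu}\ \text{ if }\langle\mu,\al_i^\vee\rangle=1.
\end{equation}
Put $\tau=q^k$. In the polynomial representation $\bZ[\widehat P]$, the element $X^\mu$ multiplies by $e^\mu$, the group $\Omega$ permutes monomials, and $T_i$ acts by $\tau^{-1/2}\sT_i$, where
\begin{equation}\label{DL}
\sT_if=\tau s_if+(\tau-1)\frac{f-s_if}{1-e^{\al_i}}.
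\end{equation}
Let $\sY^\beta$ be the operator of $T_{t_\beta}$ for dominant $\beta\in P^\vee$. These operators extend to a representation $\beta\mapsto\sY^\beta$ of $P^\vee$ satisfying the Bernstein relation
\begin{equation}\label{bern}
\sT_i\sY^\beta-\sY^{s_i\beta}\sT_i=(\tau-1)\frac{\sY^\beta-\sY^{s_i\beta}}{1-\sY^{-\al_i^\vee}}\qquad(i\in I).
\end{equation}

The Macdonald polynomial $P_\la(q,q^k)$ is the unique element of the form $\chi_\la+\sum_{\eta<\la}c_\eta(q)\chi_\eta$ orthogonal to all $\chi_\eta$, $\eta<\la$, for the form
\begin{equation}\label{form}
\langle f,g\rangle_k=\text{constant term of }\ \bar f\,g\prod_{\al\in\Phi}\prod_{j=0}^{k-1}(1-q^je^\al).
\end{equation}
Here the bar sends $e^\mu$ to $e^{-\mu}$ for $\mu\in P$ and fixes $q$.

\subsection{The Springer resolution}
Let $L$ be a simply connected semisimple group and $X=T^*(L/B_L)$. For a simple root $\al_i$ let $P_i$ be the minimal parabolic subgroup and $X_i=T^*(L/P_i)$. The variety $D_i=X_i\times_{L/P_i}L/B_L$ comes with a $\mathbb P^1$-bundle $p\colon D_i\to X_i$ and an embedding $\iota\colon D_i\hookrightarrow X$ as a divisor. Put $Y_i=D_i\times_{X_i}D_i$, and let $Z_i\subset X\times X$ be the reduced union of $Y_i$ and the diagonal $\Delta$. Let $\cO_\Delta(\mu)$ be the line bundle on $\Delta$ associated with the $B_L$-module $\bC_\mu$. It has degree $-\langle\mu,\al_i^\vee\rangle$ on the fibers of $p$. We denote convolution of kernels by $\star$.

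\begin{thm}[{\cite{R}, \cite[Sections 1--2]{BR}}]\label{BR}
The following hold for $L\times\mathbb G_m$-equivariant kernels on $X\times X$, where $\mathbb G_m$ dilates the cotangent fibers.

\textup{(a)} The kernel $\cO_{Z_i}$ is invertible, and its inverse is a line bundle on $Z_i$.

\textup{(b)} For a reduced expression $w=s_{i_1}\cdots s_{i_n}$, the convolution $\cO_{Z_{i_1}}\star\dots\star\cO_{Z_{i_n}}$ is a sheaf, and it depends only on $w$ up to isomorphism.

\textup{(c)} If $\langle\mu,\al_i^\vee\rangle=1$, then $\cO_{Z_i}\star\cO_\Delta(\mu)\star\cO_{Z_i}\simeq\cO_\Delta(s_i\mu)$ up to a character of $\mathbb G_m$.
\end{thm}

\section{The double affine braid group action}\label{action}

Define endofunctors of $\cD(\fI_k)$ by $X^\mu=\bC_\mu\otimes-$ and
\[
T_i=X^{-k\delta/2}\Cone(\mathrm{id}\to\Res_i\Ind_i)[-1],\qquad i\in\widehat I.
\]
An element $\pi\in\Omega$ is induced by a $\bC[t,t^{-1}]$-linear automorphism of the loop algebra which preserves $\fI$ and sends $\fp_i$ to $\fp_{\pi(i)}$. Transporting modules along it, and regrading by $\pi$, gives a functor that we also call $\pi$. The automorphism is determined up to the adjoint torus, and this ambiguity does not change the isomorphism class of the functor.

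\begin{lem}\label{chT}
One has $\ch T_iM=-\tau^{-1/2}\sT_i\ch M$.
\end{lem}
\begin{proof}
The functor $\bL_i$ acts on characters by the Demazure operator $g\mapsto(g-e^{-\al_i}s_ig)/(1-e^{-\al_i})$. Let $f=\ch M$. By \eqref{ind} the cone in the definition of $T_i$ has character
\[
\frac{(1-\tau e^{-\al_i})f-(e^{-\al_i}-\tau)s_if}{1-e^{-\al_i}}-f=\sT_if.\qedhere
\]
\end{proof}

\subsection{Base change}
Fix $J\subsetneq\widehat I$ and put $L=L_J$. Consider
\[
A=\mathrm U(\fr_J/t^k\fr_J),\qquad \fz=t^k\fp_J/t^k\fr_J\simeq\fl_J\otimes\bC_{k\delta}.
\]
Since $[t^k\fp_J,\fr_J]\subset t^k\fr_J$, the subspace $\fz$ is central in $A$. By the PBW theorem $A$ is an $L$-equivariant algebra which is free over $S(\fz)=\bC[\fz^*]$.

For $K\subset J$ let $P_K\subset L$ be the parabolic subgroup. Let $\fz_K=t^k\fp_K/t^k\fr_J\subset\fz$; it corresponds to the parabolic subalgebra $\fp_K\cap\fl_J$. Then
\[
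X_K=L\times^{P_K}\fz_K^\perp=T^*(L/P_K),
\]
and the natural map $X_K\to\fz^*$ is the moment map. The center of $L$ acts on $X_K$ by dilations, through the nontrivial character $k\delta$. So Theorem \ref{BR} applies to $X=X_\emptyset$, after passing to a finite cover of $L$.

Let $\cQ(X_K)$ be the dg derived category of $L$-equivariant quasi-coherent sheaves. It is a module category over $\cQ(\fz^*)$, and $A$ is an algebra in $\cQ(\fz^*)$. Let $\cQ(X_K)_A$ be the category of $A$-modules in $\cQ(X_K)$. Every $\cQ(\fz^*)$-linear functor induces a functor on $A$-modules, compatibly with compositions, adjunctions and cones.

\begin{prop}\label{bc}
The category $\cD(\fp_{K,k})$ is a full subcategory of $\cQ(X_K)_A$. For $i\in J$ the functor $\Res_i$ is induced by $\iota_*p^*\colon\cQ(X_i)\to\cQ(X)$.
\end{prop}
\begin{proof}
As $A$ is flat over $\bC[\fz^*]$, the category $\cQ(X_K)_A$ is the derived category of equivariant modules over the sheaf of algebras $\cO_{X_K}\otimes_{\bC[\fz^*]}A$. Restriction to the fiber $\fz_K^\perp$ identifies these modules with $P_K$-equivariant modules over
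\[
A/(\fz_K)=\mathrm U(\fr_J/t^k\fp_K).
\]
Since $\fp_{K,k}=(\fp_K\cap\fl_J)\ltimes\fr_J/t^k\fp_K$, they are the $\fp_{K,k}$-modules integrable over $P_K$. The complexes with finite-dimensional total cohomology form $\cD(\fp_{K,k})$.

We have $D_i=L\times^{B_J}\fz_i^\perp$. In terms of fibers, $p^*$ restricts equivariance from $P_i$ to $B_J$, and $\iota_*$ is inflation along $A/(\fz_\emptyset)\to A/(\fz_i)$. Their composition is $\Res_i$.
\end{proof}

The left adjoint of $\iota_*p^*$ is $\mathcal F\mapsto p_*(\iota^*\mathcal F\otimes\omega_p)[1]$, where $\omega_p$ is the relative canonical bundle. Hence $X^{k\delta/2}T_i$ is induced by a kernel $\cK_i$ on the derived fiber product $X\times_{\fz^*}X$. This kernel is a sheaf, namely the extension
\begin{equation}\label{K}
0\to(\omega_p\boxtimes\cO)|_{Y_i}\to\cK_i\to\cO_\Delta\to0
\end{equation}
whose class is the unit of adjunction, up to sign. Let $\cM$ be the line bundle on $X$, pulled back from $L/B_J$, which has degree one on the fibers of $p$ for every $i\in J$.

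\begin{lem}\label{kernel}
On $X\times X$ one has $\cK_i\simeq\cO_{Z_i}\otimes(\cM^{-1}\boxtimes\cM)$.
\end{lem}
\begin{proof}
The scheme $\Delta\cap Y_i$ is the diagonal divisor $D_i\subset Y_i$. For a line bundle $\mathcal F$ on $Y_i$, the local Koszul resolution of $\cO_\Delta$ therefore gives $\mathcal Hom(\cO_\Delta,\mathcal F)=0$ and $\mathcal Ext^1(\cO_\Delta,\mathcal F)=\mathcal F(D_i)|_{D_i}$. For $\mathcal F=\omega_p\boxtimes\cO$ the last sheaf is $\cO_{D_i}$. Its invariant sections are constant, because dilations contract $D_i$ onto $L/B_J$. So there is at most one nonsplit equivariant extension \eqref{K}, up to isomorphism of the middle term.

The extension $\cK_i$ is nonsplit, since the unit of adjunction is nonzero. Next, $\cO_{Z_i}$ is a nonsplit extension of $\cO_\Delta$ by $\cO_{Y_i}(-D_i)$. The line bundles $\cO_{Y_i}(-D_i)\otimes(\cM^{-1}\boxtimes\cM)$ and $\omega_p\boxtimes\cO$ have bidegree $(-2,0)$ on the fibers of $Y_i\to X_i$, and both restrict to $\omega_p$ on $D_i$. Hence they are isomorphic, and the lemma follows.
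\end{proof}

\subsection{Proof of Theorem A}
The classical scheme underlying $X\times_{\fz^*}X$ is closed in $X\times X$. So the direct image from $X\times_{\fz^*}X$ to $X\times X$ is $t$-exact, conservative, and fully faithful on sheaves. It also commutes with convolution. Consequently, if two convolutions of kernels become isomorphic \emph{sheaves} on $X\times X$, then they are isomorphic on $X\times_{\fz^*}X$, and they induce isomorphic functors on $\cQ(X)_A$.

By Lemma \ref{kernel}, the kernels $\cK_i$, $i\in J$, are obtained from the $\cO_{Z_i}$ by conjugation with a single line bundle. This conjugation fixes each $\cO_\Delta(\mu)$. All the relations in Theorem \ref{BR} are isomorphisms of sheaves, so they pass to the functors on $\cQ(X)_A$.

Take $J=\{i\}$. Theorem \ref{BR}(a) shows that $T_i$ is invertible on $\cQ(X)_A$. Its inverse is its right adjoint,
\begin{equation}\label{inv}
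T_i^{-1}M=X^{k\delta/2}\Cone\bigl(\Res_i(\Ind_iM^*)^*\to M\bigr),
\end{equation}
which preserves $\cD(\fI_k)$. If $\langle\mu,\al_i^\vee\rangle=1$, Theorem \ref{BR}(c) gives $T_iX^\mu T_i\simeq X^{s_i\mu}$ up to a grading shift. The shift is trivial by Lemma \ref{chT}, because $\sT_i1=\tau$ and $\sT_ie^\mu=e^{s_i\mu}$. If $\langle\mu,\al_i^\vee\rangle=0$, then $\bC_\mu$ is a $\fp_{i,k}$-module, so $X^\mu$ commutes with $T_i$. This proves \eqref{cross}.

If $i\ne j$ and $s_is_j$ has finite order, then $J=\{i,j\}$ is a proper subset of $\widehat I$. For this $J$, Theorem \ref{BR}(b) gives the braid relation between $T_i$ and $T_j$. The relations involving $\Omega$ hold by transport of structure. Together with Lemma \ref{chT} this proves (a).

For (b) take $k=1$ and $J=I$. Then $L=G\times\mathbb G_m$ and $A=S(\fz)$, so $\cQ(X)_A=\cQ(X)$. An equivariant sheaf corresponds to a finite-dimensional module exactly when it is coherent and supported set-theoretically on the zero section. By Lemma \ref{kernel}, the functors $T_i$, $i\in I$, and $X^\mu$ are the generators of \cite{BR} conjugated by $\cM$.\qed

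\begin{rem}
For $k=1$ the functor $T_0$ does not belong to the group constructed in \cite{BR}. That group commutes with tensoring by $G$-modules, whereas $\sT_0$ does not commute with multiplication by $\chi_\theta$.
\end{rem}

\section{Primary complexes and the shift functor}\label{primary}

In this section $\fa$ is $\fg_k$ or $\fI_k$. For a lower set $\Sigma\subset P_+$ let $\cD_\Sigma\subset\cD(\fa)$ consist of the complexes whose cohomology has all its $\fh$-weights in $W\Sigma$. This triangulated subcategory is generated by the simple modules that it contains. For $\fa=\fg_k$ these are the grading shifts of $V_\eta$, $\eta\in\Sigma$. We use the lower sets $\{\eta\le\la\}$ and $\{\eta\not\ge\la\}$.

\begin{dfn}
A complex $M\in\cD(\fa)$ is \emph{$\la$-primary} if $M\in\cD_{\le\la}$ and $\Ext^\bullet(M,N)=0$ for all $N\in\cD_{\not\ge\la}$.
\end{dfn}

For example, $V_\la\in\cD(\fg_1)$ is $\la$-primary, by complete reducibility.

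\begin{prop}\label{orth}
\textup{(a)} If $M$ is $\la$-primary, $N$ is $\eta$-primary and $\la\ne\eta$, then $\Ext^\bullet(M,N)=0$.

\textup{(b)} Let $M\in\cD(\fg_k)$ be nonzero and $\la$-primary. If $\la$ is maximal among the highest weights in the cohomology of $N\in\cD(\fg_k)$, then $\Ext^\bullet(M,N)\ne0$.

\textup{(c)} The character of a $\la$-primary object of $\cD(\fg_k)$ is a multiple of $P_\la(q,q^k)$.
\end{prop}
\begin{proof}
(a) By \eqref{dual} the statement is symmetric, so we may assume that $\eta\not\ge\la$. Then $N\in\cD_{\not\ge\la}$.

(b) The module $V_\la$ occurs in the cohomology of $M$, since otherwise $\Hom(M,M)=0$. By orthogonality, $\Ext^\bullet(M,N)$ can be computed in the Verdier quotient $\cD(\fg_k)/\cD_{\not\ge\la}$. In this quotient every composition factor of $H^\bullet(M)$ or $H^\bullet(N)$ vanishes, except the grading shifts of $V_\la$.

Let $a$ be the largest degree such that $H^a(M)$ contains $V_\la$. Let $F/F'$ be the uppermost factor of this kind in a composition series of $H^a(M)$. The maps $\tau_{\le a}M\to M$ and $F\to H^a(M)$ are invertible in the quotient. So there we get a morphism $M\to(F/F')[-a]$. Dually, the smallest degree in which the cohomology of $N$ contains $V_\la$ gives a morphism from a shift of $V_\la$ to $N$.

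The functor $\Hom_\fg(V_\la,H^\bullet(-))$ factors through the quotient. It sends the first morphism to a surjection onto a line, and the second one to an injection of a line. After a suitable shift the two morphisms can be composed, and the composition is nonzero.

(c) By \eqref{ext} and the Weyl integration formula, the graded Euler characteristic of $\Ext^\bullet(V_\eta,M)$ is the constant term of
\[
\frac1{|W|}\,\bar\chi_\eta\,\ch M\prod_{j=1}^{k-1}(1-q^{-j})^r\prod_{\al\in\Phi}\prod_{j=0}^{k-1}(1-q^{-j}e^{-\al}).
\]
We have $\prod_{\al\in\Phi}(1-q^{-j}e^{-\al})=q^{-j|\Phi|}\prod_{\al\in\Phi}(1-q^je^\al)$. So this constant term is a nonzero multiple of $\langle\chi_\eta,\ch M\rangle_k$, see \eqref{form}. It vanishes for $\eta<\la$ by \eqref{dual}. Since $\ch M$ is a combination of the $\chi_\eta$ with $\eta\le\la$, the claim follows.
\end{proof}

It remains to produce nonzero primary complexes. We show that each of the three steps in the Introduction preserves the property of being primary.

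\begin{lem}\label{res}
The functor $\Res_I\colon\cD(\fg_k)\to\cD(\fI_k)$ preserves $\la$-primary objects.
\end{lem}
\begin{proof}
Restriction does not change weights. By adjunction it suffices to check that $\Ind_I\bC_\mu\in\cD_{\le\mu^+}$ for $\mu\in P$. By \eqref{ind} and \eqref{bott}, each $V_\eta$ in the cohomology of this complex satisfies $\eta+\rho=(\mu+\rho-\langle S\rangle)^+$ for some $S\subset\Phi_+$. So $\eta\le\mu^+$ by \eqref{rho}.
\end{proof}

\begin{lem}\label{braid}
The extended affine braid group preserves the $\la$-primary objects of $\cD(\fI_k)$.
\end{lem}
\begin{proof}
The group acts by equivalences, so it suffices to show that it preserves each $\cD_\Sigma$. This is clear for $\Omega$, which acts on $\fh$-weights through $W$.

Let $n=\langle\nu,\al_i^\vee\rangle$. The weights of $\bL_i(\bC_\nu)$ form the $\al_i$-string from $\nu$ to $s_i\nu$ if $n\ge0$, and the string from $\nu+\al_i$ to $s_i\nu-\al_i$ if $n\le-2$. There are none if $n=-1$. Apply this to $\nu=\mu$ and $\nu=\mu-\al_i$. By \eqref{ind}, all weights of $\Ind_i\bC_\mu$ lie, modulo $\delta$, on the string from $\mu$ to $s_i\mu$. Such strings consist of weights of $V_{\mu^+}$. Dualizing gives the same statement for $(\Ind_i\bC_{-\mu})^*$. Hence $T_i$ and, by \eqref{inv}, $T_i^{-1}$ preserve $\cD_\Sigma$.
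\end{proof}

Since $t^k\fI=t^k\fb+t^{k+1}\fg[t]$, there is a surjection $\fq_{I,k+1}\to\fI_k$ with kernel $t^k\fb$. We regard $\fI_k$-modules as $\fq_{I,k+1}$-modules through it. The \emph{shift functor} is
\[
\mathbb S\colon\cD(\fI_k)\to\cD(\fg_{k+1}),\qquad \mathbb S(M)=\bL_I(\bC_{-\rho}\otimes M).
\]

\begin{prop}\label{shift}
Let $M\in\cD(\fI_k)$ be $\nu$-primary. If $\nu$ is regular, then $\mathbb S(M)$ is $(\nu-\rho)$-primary. If $\nu$ is singular, then $\mathbb S(M)=0$.
\end{prop}
\begin{proof}
By \eqref{bott}, every $V_\eta$ in the cohomology of $\mathbb S(M)$ satisfies $\eta+\rho\le\nu$.

For any $\eta\in P_+$, the two adjunctions give
\[
\Ext^\bullet_{\fg_{k+1}}(\mathbb S(M),V_\eta)=\Ext^\bullet_{\fq_{I,k+1}}(M,\bC_\rho\otimes V_\eta)=\Ext^\bullet_{\fI_k}(M,N_\eta),
\]
where $N_\eta$ has cohomology $H^\bullet(t^k\fb,\bC_\rho\otimes V_\eta)$. This cohomology is a subquotient of $\Lambda^\bullet(t^k\fb)^*\otimes\bC_\rho\otimes V_\eta$. Its $\fh$-weights have the form $\mu+\rho-\langle S\rangle$ with $\mu^+\le\eta$ and $S\subset\Phi_+$. By \eqref{rho} we get $N_\eta\in\cD_{\le\eta+\rho}$. Therefore
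\[
\Ext^\bullet(\mathbb S(M),V_\eta)=0\quad\text{unless }\eta+\rho\ge\nu.
\]
For regular $\nu$, the two statements say that $\mathbb S(M)$ is $(\nu-\rho)$-primary. For singular $\nu$, the equality $\eta+\rho=\nu$ is impossible. Then $\mathbb S(M)$ is orthogonal to every composition factor of its own cohomology, so its identity morphism is zero.
\end{proof}

\section{The Borel--Weil--Bott theorem}\label{BWB}

\subsection{The leading coefficient}
Let $\nu$ be regular and dominant. Let $E$ be the span of the $e^\mu$ with $\mu^+\le\nu$, modulo the span of those with $\mu^+<\nu$, over the field $\mathbb Q(q^{1/d})$. It has the basis $e^{w\nu}$, $w\in W$. By \eqref{DL} the operators $\sT_i$, $i\in\widehat I$, and $\pi\in\Omega$ act on $E$. Put
\[
m=\sum_{w\in W}e^{w\nu}\in E,
\]
and let $\varepsilon$ be the linear form on $E$ with $\varepsilon(e^{w\nu})=(-1)^{\ell(w)}$. The next lemma is a form of the Casselman--Shalika formula; we include the standard argument to fix the normalization.

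\begin{lem}\label{lead}
Let $\kappa=\nu+k\rho$. Then
\[
\varepsilon(\sY^{\rho^\vee}m)=q^{-\langle\kappa,\rho^\vee\rangle}\prod_{\al>0}\bigl(q^k-q^{\langle\kappa,\al^\vee\rangle}\bigr).
\]
\end{lem}
\begin{proof}
For $\mu\in W\nu+\frac1d\bZ\delta$, formula \eqref{DL} gives in $E$
\begin{equation}\label{extremal}
\sT_ie^\mu=\begin{cases}e^{s_i\mu}&\text{if }\langle\mu,\al_i^\vee\rangle>0,\\ \tau e^{s_i\mu}+(\tau-1)e^\mu&\text{if }\langle\mu,\al_i^\vee\rangle<0.\end{cases}
\end{equation}
In particular, $\sT_im=\tau m$ and $\varepsilon\sT_i=-\varepsilon$ for $i\in I$.

Let $\beta$ be dominant. Every positive affine root made negative by $t_\beta$ has the form $\al+n\delta$ with $\al>0$. So only the first case of \eqref{extremal} occurs when a reduced expression of $t_\beta$ is applied to $e^\nu$. Since $\ell(t_\beta)=2\langle\rho,\beta\rangle$, we get
\[
\sY^\beta e^\nu=\tau^{-\langle\rho,\beta\rangle}e^{t_\beta\nu}=q^{-\langle\kappa,\beta\rangle}e^\nu.
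\]
The equality of the outer terms then holds for all $\beta\in P^\vee$.

Put $y_\al=q^{\langle\kappa,\al^\vee\rangle}$ and $u_1=e^\nu$. Along a reduced expression define
\[
u_{s_iw}=\Bigl(\sT_i+\frac{1-\tau}{1-y_\al}\Bigr)u_w,\qquad\al=w^{-1}\al_i>0.
\]
By \eqref{bern} we have $\sY^\beta u_w=q^{-\langle w\kappa,\beta\rangle}u_w$. By \eqref{extremal}, the vector $u_w$ is $e^{w\nu}$ plus a combination of the $e^{v\nu}$ with $\ell(v)<\ell(w)$. Hence $m=\sum_wa_wu_w$ with $a_{w_0}=1$ for the longest element $w_0$, and
\[
F(\beta):=\varepsilon(\sY^\beta m)=\sum_{w\in W}a_w\varepsilon(u_w)\,q^{-\langle w\kappa,\beta\rangle}.
\]
By \eqref{bern}, $\sT_i$ commutes with $\sY^\beta+\sY^{s_i\beta}$. It has different eigenvalues on $m$ and on $\varepsilon$, so $F(\beta)+F(s_i\beta)=0$. The characters $\beta\mapsto q^{-\langle w\kappa,\beta\rangle}$ are distinct. Therefore $a_w\varepsilon(u_w)=(-1)^{\ell(w)}C$ for a constant $C$, and the case $w=w_0$ gives
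\[
C=\prod_{\al>0}\Bigl(1-\frac{1-\tau}{1-y_\al}\Bigr)=\prod_{\al>0}\frac{\tau-y_\al}{1-y_\al}.
\]
The Weyl denominator formula yields $F(\rho^\vee)=Cq^{-\langle\kappa,\rho^\vee\rangle}\prod_{\al>0}(1-y_\al)$, as required.
\end{proof}

\subsection{Proof of Theorem B}
Let $Y$ be the functor $T_{t_{\rho^\vee}}$ on $\cD(\fI_k)$; it is well defined by Theorem A. The complexes described in the Introduction are
\[
\bB_1(\mu)=\bL_I(\bC_{\mu-\rho}),\qquad\bB_{k+1}(\mu)=\mathbb S\,Y\Res_I\bB_k(\mu).
\]
Thus $\bM_1(\la)=V_\la$ and $\bM_{k+1}(\la)=\mathbb S\,Y\Res_I\bM_k(\la+\rho)$. Lemmas \ref{res} and \ref{braid} and Proposition \ref{shift} show, by induction on $k$, that $\bM_k(\la)$ is $\la$-primary. This is part (b).

By Proposition \ref{orth}(c) we can write $\ch\bM_k(\la)=c_k(\la)P_\la(q,q^k)$, with $c_1(\la)=1$. Put $\nu=\la+\rho$. The image of $\ch\bM_k(\nu)$ in $E$ is $c_k(\nu)m$. By \eqref{bott}, for $M\in\cD_{\le\nu}\subset\cD(\fI_k)$ the coefficient of $\chi_\la$ in $\ch\mathbb S(M)$ is $\varepsilon(\ch M)$. Lemmas \ref{chT} and \ref{lead} now give
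\[
c_{k+1}(\la)=c_k(\la+\rho)\prod_{\al>0}\bigl(1-q^{\langle\la+(k+1)\rho,\al^\vee\rangle-k}\bigr)
\]
up to a sign and a power of $q$. This proves (d) by induction.

All exponents in the product in (d) are positive, so $\bM_k(\la)\ne0$. Part (c) follows from Proposition \ref{orth}(a),(b).

Finally we prove (a). For singular $\mu$ we have $\bB_1(\mu)=0$. For regular $\mu$, formula \eqref{bott} gives $\bB_k(\mu)\simeq\bB_k(\mu^+)[\ell(w)]$, where $w\mu=\mu^+$. The inequalities $|\langle\mu,\al^\vee\rangle|\ge k$ hold for all roots exactly when $\la=\mu^+-k\rho$ is dominant. In that case $\bB_k(\mu^+)=\bM_k(\la)\ne0$. Otherwise $j=\min_{i\in I}\langle\mu^+,\al_i^\vee\rangle$ satisfies $1\le j<k$. Then $\bB_j(\mu^+)$ is primary for the singular dominant weight $\mu^+-j\rho$. Proposition \ref{shift} gives $\bB_{j+1}(\mu^+)=0$, and hence $\bB_k(\mu)=0$.\qed

\medskip
We spell out the first two truncations in terms of coherent sheaves.

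\begin{cor}
\textup{(a)} Let $x,y$ lie in the group generated by $T_0,\dots,T_r$ and $\Omega$. For $\la\ne\eta$, all $G$-equivariant Ext groups on $T^*(G/B)$ between $x(V_\la\otimes\cO_{G/B})$ and $y(V_\eta\otimes\cO_{G/B})$ vanish.

\textup{(b)} For each $\la\in P_+$ there is a bounded complex of finitely generated graded free $G$-equivariant $S(\fg)$-modules with the following properties. Its generators have highest weights $\ge\la$. Its homology is nonzero and finite-dimensional, and has highest weights $\le\la$.
\end{cor}
\begin{proof}
Part (a) follows from Lemmas \ref{res} and \ref{braid} and Proposition \ref{orth}(a). For (b) take the minimal free resolution of $\bM_2(\la)$ over $\mathrm U(t\fg)=S(\fg)$. The module $V_\eta$ occurs among its generators exactly when $\Ext^\bullet(\bM_2(\la),V_\eta)\ne0$.
\end{proof}

\begin{example}\label{sl2}
Let $\fg=\mathfrak{sl}_2$, with standard basis $e,h,f$, and identify weights with integers. Then $t_{\rho^\vee}=\pi s_1$. Up to shifts, $Y\Res_IV_{n+1}$ is the module on which $e$ acts by zero and $tf$ acts by a single Jordan block. It has weight $n+1-2j$ in degree $j$, for $0\le j\le n+1$. By \eqref{bott}, the complex $\bM_2(n)$ has cohomology in two adjacent degrees, with characters
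\[
\sum_{0\le2j\le n}q^j\chi_{n-2j}\qquad\text{and}\qquad\sum_{0\le2j\le n}q^{n+1-j}\chi_{n-2j}.
\]
The first one is the character of the fusion product $V_{\lceil n/2\rceil}*V_{\lfloor n/2\rfloor}$. Their difference is $(1-q^{n+1})P_n(q,q^2)$. For $n=2$ this reads $(1-q^3)P_2(q,q^2)=(1-q^3)\chi_2+q-q^2$.
\end{example}

\appendix
\section{Main objects}

Lie algebras:

\smallskip\noindent
$\fg_k=\fg[t]/t^k\fg[t]$, $\fI_k=\fI/t^k\fI$ -- truncated current and Iwahori algebras;\\
$\fp_{J,k}\supset\fq_{J,k}$ -- truncated parahoric algebra and the image of $\fI_k$ in it.

\medskip
Functors and operators:

\smallskip\noindent
$\bL_J$ -- Borel--Weil--Bott induction from $\fq_{J,k}$ to $\fp_{J,k}$;\\
$\Res_J$, $\Ind_J$ -- restriction along $\fI_k\to\fp_{J,k}$ and its left adjoint;\\
$T_i$, $X^\mu$, $\pi$ -- generators of the double affine braid group;\\
$Y$ -- the braid lifting the translation by $\rho^\vee$;\\
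$\sT_i$, $\sY^\beta$ -- Demazure--Lusztig and Cherednik operators;\\
$\mathbb S\colon\cD(\fI_k)\to\cD(\fg_{k+1})$ -- the shift functor.

\medskip
Complexes:

\smallskip\noindent
$\bB_k(\mu)$ -- the complex of $\fg_k$-modules induced from a weight $\mu$;\\
$\bM_k(\la)=\bB_k(\la+k\rho)$ -- the $\la$-primary complex of Theorem B.

\end{document}
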